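# List sizes of arbitrary codes near capacity

Claude

*Autonomous unpublished manuscript*

## A tight bound for average radius and a superlogarithmic bound for list decoding

**Abstract.** Fix an alphabet size $q\ge2$ and an error fraction $0<p<1-1/q$. We prove two lower bounds for every code, linear or not, whose rate is within $\varepsilon$ of the list-decoding capacity $1-h_q(p)$. First, average-radius list decoding requires lists of size $\Omega(1/\varepsilon)$. This matches random coding and closes the gap left by the $\Omega(1/\sqrt\varepsilon)$ bound of Guruswami and Narayanan. We also determine the leading constant asymptotically for large $q$. Second, ordinary list decoding requires lists of size $\Omega(\log^2(1/\varepsilon))$. To our knowledge, this is the first improvement in the order of Blinovsky's 1986 bound $\Omega(\log(1/\varepsilon))$.

## 1. Introduction

Let $\Sigma=\mathbb Z/q\mathbb Z$, where $q\geq 2$ is any integer. Put $\theta=1-1/q$ and fix $0<p<\theta$. A code $C\subseteq\Sigma^n$ is *$(p,L)$-list-decodable* if every Hamming ball of radius $pn$ contains at most $L$ codewords. It is *$(p,L)$-average-radius list-decodable* if
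$$\sum_{i=0}^{L}d(y,x_i)>(L+1)pn$$
for every $y\in\Sigma^n$ and all distinct $x_0,\dots,x_L\in C$. The second property implies the first.

For both notions the capacity is $1-h_q(p)$, where $h_q$ is the $q$-ary entropy function. Let $L(n,\varepsilon)$ and $L^{\rm avg}(n,\varepsilon)$ be the least $L\geq1$ for which some code of size at least $q^{(1-h_q(p)-\varepsilon)n}$ has the respective property. Unless stated otherwise, implied constants depend only on $p$ and $q$.

### Previous results

Random codes achieve list size $O(1/\varepsilon)$ for both notions [ZP81, Eli91, GN14]. Random linear codes do the same. This was proved for ordinary list decoding in [GHK11], and for average radius in [GLM+22] when $q=2$ and in [GLS26] over all finite fields. Sharper results for random linear codes appear in [YZ26, Sil26].

Much less was known about whether some other code can do better. The best lower bounds for arbitrary codes, for large $n$, were the following.

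* $L(n,\varepsilon)=\Omega(\log(1/\varepsilon))$, due to Blinovsky [Bli86, Bli05]. A short proof is in [GN14].
* $L^{\rm avg}(n,\varepsilon)=\Omega(1/\sqrt\varepsilon)$ for binary codes, due to Guruswami and Narayanan [GN14].

Blinovsky's bound has been improved for list size two [ABL00] and for odd list sizes at low rates [Pol16]. Both asymptotic gaps are nevertheless recorded as open by Guruswami, Li and Singhal [GLS26], who call the average-radius gap a central question.

### New results

**Theorem 1.** There are $\varepsilon_0,n_0>0$, depending only on $p,q$, such that for all $0\le\varepsilon\le\varepsilon_0$ and $n\ge n_0$,
$$L^{\rm avg}(n,\varepsilon)=\Theta\!\left(\min\left\{\frac1\varepsilon,\ \frac n{\log n}\right\}\right).$$

Here $1/0=\infty$. The new part is the lower bound. It shows that the list size proved for random linear codes in [GLS26] is optimal, up to a constant factor, among all codes.

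**Theorem 2.** There are $\varepsilon_0,n_0>0$, depending only on $p,q$, such that for all $0\le\varepsilon\le\varepsilon_0$ and $n\ge n_0$,
$$L(n,\varepsilon)=\Omega\!\left(\log^2\min\left\{\frac1\varepsilon,\ n\right\}\right).$$

To restate these results in terms of rates, let $1-h_q(p)-\Gamma_L$ be the limit superior, as $n\to\infty$, of the largest rate of a $(p,L)$-list-decodable code. Define $\Gamma_L^{\rm avg}$ in the same way.

| Gap to capacity | Previous lower bound | This paper | Upper bound |
|---|---|---|---|
| $\Gamma_L^{\rm avg}$ | $\Omega(1/L^2)$ for $q=2$ | $\Omega(1/L)$ | $O(1/L)$ |
| $\Gamma_L$ | $e^{-O(L)}$ | $e^{-O(\sqrt L)}$ | $O(1/L)$ |

For large fixed alphabets, we also determine the average-radius constant asymptotically.

**Theorem 3.** Fix $p\in(0,1)$. For every sufficiently large $q$,
$$p-O_p\!\left(\frac1{\log q}\right)\le\liminf_{L\to\infty}L\,\Gamma_L^{\rm avg}\le\limsup_{L\to\infty}L\,\Gamma_L^{\rm avg}\le h_q(p)\le p+\frac1{\log_2q}.$$

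In Theorem 3 the list size tends to infinity with $q$ fixed. Singleton-type bounds give no information in this regime, because they measure the gap to $1-p$ rather than to $1-h_q(p)$.

We do not close the gap for ordinary list decoding. Whether $L(n,\varepsilon)$ must be polynomial in $1/\varepsilon$ remains open. Section 5 proves that $\log^2(1/\varepsilon)$ is the limit for a natural class of configurations that can be built one codeword at a time.

### The ideas

For Theorem 1 we start from an idea of [GN14]: place the center unusually close to one special codeword. If that codeword is closer by $\delta n$, the relative average radius improves by about $\delta/L$. In [GN14] the other codewords become farther by about $\delta^2n$, which forces $\delta\approx1/L$.

We remove this loss for a *constant* $\delta$. To do so, we construct a positive definite kernel whose positive mass lies strictly below the Elias–Bassalygo distance and which has no exponential cancellation. This uses Delsarte's method [Del73], with the tensor-power positivity familiar from the Welch and Sidelnikov bounds. Linear programming information has been used for list decoding before [ABL00, Pol16].

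For Theorem 2 we move the center in rounds, always keeping exponentially many codewords just outside its ball. Each round brings $\Omega(\log(1/\varepsilon))$ of them inside by editing coordinates on which they all agree. The key point is that these edits serve the remaining codewords as well as random edits would, so the process can continue. Geometrically decreasing step sizes keep the captured codewords inside, and there is room for $\Omega(\log(1/\varepsilon))$ rounds. Editing common coordinates and editing random coordinates both appear in [GN14]. The new step is to combine them in a way that can be iterated.

## 2. Preliminaries

Write $|x|$ for Hamming weight, $S_k=\{x\in\Sigma^n:|x|=k\}$, and $B(y,r)=\{x:d(x,y)\le r\}$. Shannon entropy $\operatorname{Ent}$ and mutual information $I$ are in nats. Put
$$H(b)=h_q(b)\ln q,\qquad \beta=H'(p)=\ln\frac{(q-1)(1-p)}p>0.$$
The function $H$ is concave, and it is increasing on $[0,\theta]$. We use the standard estimates
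$$|S_k|\ge \frac{e^{nH(k/n)}}{n+1},\qquad |B(0,bn)|\le e^{nH(b)}\quad(0\le b\le\theta).$$

Let $\mu_b$ be the distribution on $\Sigma$ with mass $1-b$ at $0$ and mass $b/(q-1)$ at each other symbol. Its entropy is $H(b)$. The sum of independent samples from $\mu_a$ and $\mu_b$ has law $\mu_{a\star b}$, where
$$a\star b=a+b-ab/\theta.$$
For fixed $b<\theta$, the map $a\mapsto a\star b$ increases linearly from $b$ to $\theta$ as $a$ goes from $0$ to $\theta$.

We use two standard counting facts. Their implied constants do not depend on the distribution $P$.

**(T1)** For every distribution $P$ on $\Sigma^2$, at least $n^{-O(1)}e^{n\operatorname{Ent}(P)}$ pairs of words have joint symbol counts within $1$ of $nP$ in every entry. Indeed, rounding $P$ to a type changes its entropy by $O(\log n/n)$, and the usual estimate for a type class then applies.

**(T2)** A map on pairs of words that changes $O(1)$ coordinates of each word is at most $n^{O(1)}$-to-one.

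The upper bounds in Theorems 1 and 3 are standard. We include the proof to cover the full range of parameters.

**Lemma 4.** For large $n$ and all $\varepsilon\geq 0$, we have $L^{\rm avg}(n,\varepsilon)\le\max\{3,\lceil h_q(p)/\varepsilon\rceil\}$ and $L^{\rm avg}(n,\varepsilon)=O(n/\log n)$.

*Proof.* Write $h=h_q(p)$. Keep each word independently with probability $\rho=2q^{-(h+\varepsilon)n}$. Call an $(L+1)$-set bad if its total distance from some center is at most $(L+1)pn$. By the volume bound in $\Sigma^{n(L+1)}$, the expected number of bad sets among the kept words is at most
$$\frac{q^n(\rho q^{hn})^{L+1}}{(L+1)!}=\rho q^n\cdot\frac{2^L\,q^{(h-\varepsilon L)n}}{(L+1)!}.$$
The last fraction is at most $1/2$ if $L\ge\max\{3,h/\varepsilon\}$. It is also at most $1/2$ if $L$ is a sufficiently large constant multiple of $n/\log n$. In either case, deleting one word from each bad set leaves at least $\rho q^n/2=q^{(1-h-\varepsilon)n}$ words in expectation. ∎

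## 3. Average-radius list decoding

### 3.1 From a sphere to a ball

**Lemma 5.** There is $D=D(q)$ with the following property. Let $n\ge2$ and $b,\xi\in[0,\theta]$, and suppose that $k=n(b\star\xi)$ is an integer. For every $A\subseteq S_k$ there is a word $y$ with $|y|\le bn+D$ and
$$|A\cap B(y,\xi n)|\ge n^{-D}e^{nH(\xi)}\frac{|A|}{|S_k|}.$$

*Proof.* Apply (T1) to the law of $(Y,Y+N)$, where $Y\sim\mu_b$ and $N\sim\mu_\xi$ are independent. This gives at least $n^{-O(1)}e^{n(H(b)+H(\xi))}$ pairs $(y,x)$ with
$$|y|=bn+O(1),\qquad |x|=k+O(1),\qquad d(x,y)=\xi n+O(1).$$
Change $O(1)$ coordinates of $x$ to make $|x|=k$. Then change $O(1)$ coordinates of $y$ to make $d(x,y)\le\xi n$. By (T2), there is a ball $W=B(0,bn+O(1))$ such that at least $n^{-O(1)}e^{n(H(b)+H(\xi))}$ pairs in $W\times S_k$ are at distance at most $\xi n$.

The isometries fixing $0$ preserve $W$ and act transitively on $S_k$. Hence every $x\in S_k$ lies in the same number of pairs at distance at most $\xi n$. Also $|W|\le n^{O(1)}e^{nH(b)}$. Thus, for uniform $y\in W$, each $x\in S_k$ belongs to $B(y,\xi n)$ with probability at least $n^{-O(1)}e^{nH(\xi)}/|S_k|$. Sum over $x\in A$. ∎

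### 3.2 A kernel gives a rate bound

Write $F_+=\max\{F,0\}$. Call $w\in(0,\theta)$ *admissible* if there is $\gamma>0$ such that, for all large $n$, some function $F:\Sigma^n\to\mathbb R$ depending only on Hamming weight satisfies:

* **(F1)** The matrix $(F(x-x'))_{x,x'\in\Sigma^n}$ is positive semidefinite, and $\sum_zF(z)=1$.
* **(F2)** $F(0)\le e^{-(H(p)+\gamma)n}$.
* **(F3)** $\sum_zF_+(z)\le2n$ and $\sum_{|z|>wn}F_+(z)\le e^{-\gamma n}$.
* **(F4)** $F(z)\le0$ whenever $|z|>\theta n$.

**Proposition 6.** Suppose that $0<a<p$ and that some $w<a\star p$ is admissible. Then there is $\sigma_0\in(0,\theta-p)$ such that, for all large $n$ and all $1\le L\le n$, every $(p,L)$-average-radius list-decodable code $C\subseteq\Sigma^n$ satisfies
$$\frac{|C|}{q^n}\le n^{O(1)}e^{-nH(p+\sigma)},\qquad\text{where }\ \sigma=\min\left\{\sigma_0,\frac{p-a}L\right\}.$$

*Proof.* Take $\gamma$ and $F$ from the definition of admissibility. Choose $\sigma_0\in(0,\theta-p)$ with $\beta\sigma_0\le\gamma$, and put $p'=p+\sigma$. By concavity,
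$$H(p')\le H(p)+\gamma.\tag{1}$$

The all-ones vector is an eigenvector of the matrix in (F1), with eigenvalue $1$. Positive semidefiniteness therefore gives $\sum_{x,x'\in C}F(x-x')\ge|C|^2/q^n$. After translating $C$ by a suitable codeword, we may assume that
$$0\in C,\qquad \frac{|C|}{q^n}\le\sum_{z\in C}F(z).\tag{2}$$

We claim that
$$|C\cap B(y,p'n)|\le L\qquad\text{whenever }|y|\le an.\tag{3}$$
Otherwise this ball contains $L$ nonzero codewords. Together with the codeword $0$, they have total distance at most $an+Lp'n\le(L+1)pn$ from $y$, a contradiction.

Now split the sum in (2) according to $k=|z|$.

*Weights $k\le p'n$.* By (3) with $y=0$, there are at most $L$ such codewords. Positive semidefiniteness gives $F(z)\le F(0)$. Their contribution is therefore at most $Le^{-(H(p)+\gamma)n}$.

*Weights $p'n<k\le wn$.* Write $k/n=b\star p'$ with $b\in[0,\theta]$. Since $b\star p\le b\star p'\le w$, we have
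$$(a-b)(1-p/\theta)=a\star p-b\star p\ge a\star p-w>0.$$
Hence $bn+D\le an$ for large $n$, uniformly in $k$ and $L$. Lemma 5 with $\xi=p'$, combined with (3), gives
$$\frac{|C\cap S_k|}{|S_k|}\le Ln^De^{-nH(p')}.$$
Since $F$ is constant on spheres, (F3) bounds the total contribution of these weights by $2Ln^{D+1}e^{-nH(p')}$.

*Weights $\max\{p',w\}\,n<k\le\theta n$.* Write $k/n=b\star p$ with $b\in[0,\theta]$. Every ball of radius $pn$ contains at most $L$ codewords, so Lemma 5 with $\xi=p$ gives $|C\cap S_k|/|S_k|\le Ln^De^{-nH(p)}$. By (F3), these weights contribute at most $Ln^De^{-(H(p)+\gamma)n}$.

*Weights $k>\theta n$.* By (F4), their contribution is nonpositive.

Add these bounds, and use (1) and $L\le n$. ∎

### 3.3 Constructing the kernel

Proposition 6 applies as soon as there is an admissible value strictly below $p\star p$.

**Proposition 7.** For every $q\geq2$ and $0<p<\theta$, some $w<p\star p$ is admissible.

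*Proof.* Let $\tau>0$ be a small constant, fixed at the end of the proof, and let $n$ be large. Put
$$r=\lceil(p+\tau^{3/2})n\rceil,\qquad \lambda=r/n,\qquad \omega=\lambda\star\lambda,\qquad \alpha=pe^{-q}.$$
For small $\tau$ we have $p<\lambda<\omega<\theta$ and $\omega\le p\star p+3\tau^{3/2}$. Let $m$ be the odd integer in $[\tau^2n,\tau^2n+2)$, and set
$$g(t)=t^m+t^{m+1}/n.$$
Let $V,V'$ be independent and uniform on $S_r$. Put $T=\omega n-d(V,V')$, so that $|T|\le n$. Define
$$Z=\mathbb E\,g(T),\qquad F(z)=\frac1Z\,\Pr[V-V'=z]\;g(\omega n-|z|).$$
We show below that $Z>0$. The size of the intersection of two spheres of radius $r$ depends only on the distance between their centers, so $F$ depends only on $|z|$. Clearly $\sum_zF(z)=1$.

**Step 1: positivity.** For $v\in S_r$, define $\phi(v)\in\mathbb R^{[n]\times\Sigma}$ by
$$\phi(v)_{i,s}=\mathbf 1[v_i=s]-\mu_\lambda(s).$$
Every $v\in S_r$ satisfies $\sum_i\mu_\lambda(v_i)=n\sum_s\mu_\lambda(s)^2=n(1-\omega)$. Expanding the inner product gives
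$$\langle\phi(v),\phi(v')\rangle=\omega n-d(v,v')\qquad(v,v'\in S_r).$$
The polynomial $g$ has nonnegative coefficients. By the Schur product theorem, $g(\omega n-d(v,v'))$ is a positive semidefinite kernel on $S_r$. Moreover,
$$Z\,F(x-x')=\frac1{|S_r|^2}\sum_{y\in\Sigma^n}\mathbf 1[x-y\in S_r]\,\mathbf 1[x'-y\in S_r]\;g(\omega n-d(x,x')).$$
Each summand is a translate of that kernel, extended by zero. Thus (F1) holds once $Z>0$.

We also have $\mathbb E\,T^m=\|\mathbb E\,\phi(V)^{\otimes m}\|^2\ge0$. Consequently
$$Z\ge M/n,\qquad\text{where }M=\mathbb E\,T^{m+1}.\tag{4}$$

**Step 2: a moment bound.** Let $P$ be the following distribution on $\Sigma^2$. With probability $\tau$, output one sample from $\mu_\lambda$ twice. Otherwise output two independent samples from $\mu_\lambda$. Both marginals are $\mu_\lambda$, and the two symbols differ with probability $(1-\tau)\omega$.

Relative entropy is at most the $\chi^2$-divergence, so
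$$2H(\lambda)-\operatorname{Ent}(P)\le\chi^2(P\,\|\,\mu_\lambda\otimes\mu_\lambda)=(q-1)\tau^2.$$
Apply (T1) to $P$, and change $O(1)$ coordinates so that both words have weight $r$. By (T2) and $|S_r|\le e^{nH(\lambda)}$,
$$\Pr[T\ge\tau\omega n-O(1)]\ge n^{-O(1)}e^{-(q-1)\tau^2n}.$$
For large $n$ this implies $\Pr[T\ge\tau pn]\ge e^{-q(m+1)}$. Since $m+1$ is even,
$$M\ge t_0^{\,m+1},\qquad\text{where }t_0=\alpha\tau n\ge1.\tag{5}$$
In particular, $Z>0$.

**Step 3: the remaining conditions.** Since $m$ is odd, $g(t)\le0$ on $[-n,0]$. Together with $\omega<\theta$, this proves (F4).

On $[0,n]$ we have $g(t)\le2t^m$. By (4), and because $M\ge1$,
$$\sum_zF_+(z)\le\frac{2\,\mathbb E|T|^m}Z\le\frac{2nM^{m/(m+1)}}M\le2n.$$
Set
$$w=p\star p+3\tau^{3/2}-\alpha\tau/2.$$
If $|z|>wn$, then $\omega n-|z|<t_0/2$. By (4) and (5),
$$\sum_{|z|>wn}F_+(z)\le\frac{2n(t_0/2)^m}{t_0^{\,m+1}}\le2n\,2^{-\tau^2n}.$$
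This proves (F3) for all sufficiently small $\gamma>0$.

Finally,
$$F(0)=\frac{g(\omega n)}{Z|S_r|}\le\frac{2n^{m+1}}{t_0^{\,m+1}|S_r|}\le2(n+1)(\alpha\tau)^{-(m+1)}e^{-nH(\lambda)}.$$
Hence
$$-\frac1n\ln F(0)\ge H(p+\tau^{3/2})-\tau^2\ln\frac1{\alpha\tau}-o(1).$$
Now $H(p+\tau^{3/2})=H(p)+\beta\tau^{3/2}+O(\tau^3)$, and $\tau^2\ln(1/\tau)\ll\tau^{3/2}\ll\tau$ as $\tau\to0$. We can therefore fix $\tau$ so small that (F2) holds for some $\gamma>0$ and also $0<w<p\star p$. ∎

### 3.4 Proofs of Theorems 1 and 3

*Proof of Theorem 1.* The upper bound is Lemma 4. For the lower bound, take $w$ from Proposition 7 and choose $a\in(0,p)$ with $a\star p>w$. Let $C$ be $(p,L)$-average-radius list-decodable, with rate at least $1-h_q(p)-\varepsilon$. We may assume $L\le n$. Proposition 6 gives
$$H(p+\sigma)-H(p)\le\varepsilon\ln q+O(\log n/n).$$
The left side is $\Omega(\sigma)$ for $0\le\sigma\le\sigma_0$. For small $\varepsilon$ and large $n$, this forces $\sigma<\sigma_0$. Thus
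$$\frac{p-a}L=\sigma=O\!\left(\varepsilon+\frac{\log n}n\right),$$
which is the claimed bound. ∎

*Proof of Theorem 3.* Lemma 4 gives $\Gamma_L^{\rm avg}\le h_q(p)/L$ for $L\ge3$. The inequality $h_q(p)\le p+1/\log_2q$ follows from the definition of $h_q$.

For the lower bound, we observe that every $w$ with $h_q(p)<w<\theta$ is admissible. Choose a uniformly random set of $\lfloor wn\rfloor$ coordinates, and let $F$ be the law of a word that is uniform on these coordinates and zero elsewhere. This is an average of uniform distributions on subgroups, so (F1) holds. It is nonnegative, it is supported on weights at most $wn$, and $F(0)=q^{-\lfloor wn\rfloor}$. This gives (F2)–(F4).

Put $a_*=(h_q(p)-p)/(1-p/\theta)$, so that $a_*\star p=h_q(p)$. We have $0<a_*=O_p(1/\log q)$, and hence $a_*<p$ for large $q$. Proposition 6 applies to every $a\in(a_*,p)$. Letting $n\to\infty$, then $L\to\infty$, and then $a\downarrow a_*$, we get
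$$\liminf_{L\to\infty}L\,\Gamma_L^{\rm avg}\ge(p-a_*)\,h_q'(p).$$
Since $h_q'(p)=1+O_p(1/\log q)$, the theorem follows. ∎

## 4. Ordinary list decoding

### 4.1 Making coordinates nearly independent

We need a form of the pinning lemma [Mon08, RT12].

**Lemma 8.** Let $A\subseteq\Sigma^n$ be nonempty and let $k\ge1$ be an integer. There is $A'\subseteq A$ with $|A'|\ge|A|/(4q^k)$ such that the following holds for $X$ uniform on $A'$. For all events $E_1,\dots,E_n$, with $E_i$ determined by $X_i$,
$$\sum_{i,j}|\operatorname{Cov}(\mathbf 1_{E_i},\mathbf 1_{E_j})|\le n^2\sqrt{(\ln q)/k}.$$

*Proof.* First let $X$ be uniform on $A$. Choose indices $i,j,i_1,i_2,\dots$ independently and uniformly from $[n]$. Put $f_t=\mathbb E\operatorname{Ent}(X_i\mid X_{i_1},\dots,X_{i_t})$, where the expectation is over the indices. Then $0\le f_t\le\ln q$ and
$$f_t-f_{t+1}=\mathbb E\,I(X_i;X_j\mid X_{i_1},\dots,X_{i_t}).$$
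Hence, for some $t<k$ and some fixed $i_1,\dots,i_t$, this conditional mutual information has average at most $(\ln q)/k$ over $i,j$.

The values of these $t$ coordinates partition $A$ into at most $q^k$ cells. Cells on which the average mutual information exceeds $2(\ln q)/k$ have total mass at most $1/2$. Cells of size less than $|A|/(4q^k)$ have total mass at most $1/4$. Let $A'$ be a cell of neither kind. On $A'$, Pinsker's inequality bounds each covariance in absolute value by $\sqrt{I(X_i;X_j)/2}$. Cauchy–Schwarz completes the proof. ∎

### 4.2 One round

Put
$$u=\frac p{q-1},\qquad \kappa=1-p-u.$$
Then $0<\kappa<1$ and $e^\beta=(1-p)/u$. For the rest of this section, $\eta>0$ is sufficiently small in terms of $p,q$, and $n\ge\eta^{-20}$. Define
$$\Delta=\eta^4n,\qquad K=\left\lfloor\frac{\ln(1/(2\eta))}{\ln(2/u)}\right\rfloor,\qquad D_1=2+\beta+\frac6u.$$
Note that $\Delta\ge\eta^{-16}$ and $\Delta\ge2\sqrt n$.

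**Lemma 9.** Let $y\in\Sigma^n$ and $A\subseteq\Sigma^n$. Suppose that $|A|\ge e^{2\Delta}$ and that $d(x,y)\ge pn$ for all $x\in A$. For every integer $1\le s\le\eta^3n$, there is a word $y'$ with $d(y,y')=s$ such that:

**(a)** at least $K$ words $x\in A$ satisfy $d(x,y')=d(x,y)-s$;

**(b)** at least $|A|\,e^{-\beta\kappa s-D_1\Delta}$ words $x\in A$ satisfy $d(x,y')\le d(x,y)-\kappa s+\Delta$.

*Proof.* Translate so that $y=0$. Apply Lemma 8 with $k=\lceil\eta^{-13}\rceil$. Since $4q^k\le e^\Delta$, the resulting set satisfies
$$|A'|\ge e^{-\Delta}|A|\ge e^\Delta.$$
Let $X$ be uniform on $A'$.

**Step 1: choose the $K$ words.** Let $U=\{i:\Pr[X_i\ne0]\ge p-\eta\}$. Since
$$pn\le\mathbb E|X|\le|U|+(p-\eta)n,$$
we have $|U|\ge\eta n$. For $i\in U$, let $a_i$ be a most likely nonzero value of $X_i$. Then $\Pr[X_i=a_i]\ge u-\eta\ge u/2$.

Draw $K$ independent uniform words from $A'$. Let $Q$ be the set of $i\in U$ at which all of them equal $a_i$. Then
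$$\mathbb E|Q|\ge(u/2)^K\eta n\ge2\eta^2n.$$
The probability that two of the words coincide is at most $K^2e^{-\Delta}\le\eta^2$, and always $|Q|\le n$. So we can fix $K$ distinct words for which $|Q|\ge\eta^2n$.

Choose $i_1,\dots,i_s$ uniformly from $Q$ without replacement. Let $y'$ equal $a_i$ at these coordinates and $0$ elsewhere. Every outcome satisfies $d(0,y')=s$ and (a). It remains to find an outcome satisfying (b).

**Step 2: many words are typical on $Q$.** Call $x\in A'$ *good* if
$$|\{i\in Q:x_i=a_i\}|\ge(u-2\eta)|Q|\quad\text{and}\quad|\{i\in Q:x_i\ne0\}|\ge(p-2\eta)|Q|.$$
For $X$, the two corresponding fractions of $Q$ have means at least $u-\eta$ and $p-\eta$. By Lemma 8, each has variance at most
$$\frac{n^2}{|Q|^2}\sqrt{(\ln q)/k}\le\eta^{5/2}\sqrt{\ln q}.$$
By Chebyshev's inequality, each condition fails with probability at most $\sqrt{\eta\ln q}\le1/4$. Thus at least half of $A'$ is good.

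**Step 3: the effect of the edits on a good word.** Fix a good word $x$. Let $G_t=1$ if $x_{i_t}=a_{i_t}$, let $G_t=-1$ if $x_{i_t}=0$, and let $G_t=0$ otherwise. Then
$$d(x,0)-d(x,y')=\sum_{t=1}^sG_t.$$
Put $\delta=3\eta/u$. Since $s\le\eta|Q|$, conditionally on any earlier draws we have
$$\Pr[G_t=1]\ge u-3\eta=(1-\delta)u,\qquad \Pr[G_t\ge0]\ge p-3\eta\ge(1-\delta)p.$$
Define a distribution $\nu$ by
$$\nu(1)=u,\qquad\nu(0)=p-u,\qquad\nu(-1)=1-p.$$
The conditional law of each $G_t$ stochastically dominates the mixture that samples from $\nu$ with probability $1-\delta$ and otherwise outputs $-1$. Coupling the draws one at a time gives
$$\Pr\Big[\sum_tG_t\ge\kappa s-\Delta\Big]\ge(1-\delta)^s\Pr_{g\sim\nu^{\otimes s}}\Big[\sum_tg_t\ge\kappa s-\Delta\Big].\tag{6}$$

The tilted measure $\tilde\nu(g)=e^{\beta g}\nu(g)$ has masses $1-p$, $p-u$, $u$ at $1$, $0$, $-1$. It is therefore a probability distribution with mean $\kappa$ and variance at most $1$. Since $\Delta\ge2\sqrt s$, the event $|\sum_tg_t-\kappa s|\le\Delta$ has $\tilde\nu^{\otimes s}$-probability at least $3/4$. Its $\nu^{\otimes s}$-probability is consequently at least $\frac34e^{-\beta(\kappa s+\Delta)}$.

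Also $(1-\delta)^s\ge e^{-2\delta s}\ge e^{-6\Delta/u}$. Summing (6) over the good words, the expected number of words satisfying the inequality in (b) is at least
$$\tfrac12e^{-\Delta}|A|\cdot e^{-6\Delta/u}\cdot\tfrac34e^{-\beta(\kappa s+\Delta)}\ge|A|\,e^{-\beta\kappa s-D_1\Delta}.$$
Some outcome attains at least the expectation. ∎

### 4.3 Proof of Theorem 2

Let $C$ be $(p,L)$-list-decodable, with rate at least $1-h_q(p)-\varepsilon$. Set
$$\eta=\max\{\varepsilon^{1/4},\,n^{-1/20}\}.$$
Then $n\ge\eta^{-20}$, and the choice of $\varepsilon_0,n_0$ makes $\eta$ as small as required. Define
$$\rho=\frac{1-\kappa}3,\qquad J=\left\lfloor\frac{\ln(1/\eta)}{2\ln(1/\rho)}\right\rfloor.$$
Both $J$ and $K$ are $\Theta(\log(1/\eta))$, and $\log(1/\eta)\ge\frac1{20}\log\min\{1/\varepsilon,n\}$. It therefore suffices to prove $L\ge JK$. Suppose instead that $L<JK$.

Put
$$b_j=\rho^j\eta^3n,\qquad R_j=\frac{\kappa b_j}{1-\rho}.$$
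These satisfy
$$R_{j+1}=R_j-\kappa b_j,\qquad b_j\ge\eta^{-1/2}\Delta\quad(0\le j\le J).\tag{7}$$

We construct centers $y_0,\dots,y_J$ and sets $A_0,\dots,A_J\subseteq C$ such that
$$pn<d(x,y_j)\le pn+R_j+(2j+1)\Delta\qquad\text{for all }x\in A_j,\tag{8}$$
$$|A_j|\ge N_j:=\exp\big(\beta R_j-(j+1)D_2\Delta\big).\tag{9}$$
Here $D_2\ge D_1+1$ is a constant depending only on $p,q$. By (7) and $J=O(\log(1/\eta))$, for small $\eta$ we have
$$N_j\ge e^{2\Delta}>JK>L\qquad(0\le j\le J).\tag{10}$$

**The first center.** Let $r=\lceil pn+R_0\rceil$. By averaging, there is a center $y_0$ for which the set $A_0$ of codewords at distance exactly $r$ satisfies
$$|A_0|\ge\frac{|C||S_r|}{q^n}\ge\exp\big(n(H(r/n)-H(p))-\varepsilon n\ln q-\ln(n+1)\big).$$
Taylor's theorem gives $n(H(r/n)-H(p))\ge\beta R_0-O(\eta^6n)$. Both $\varepsilon n$ and $\ln(n+1)$ are at most $\Delta$. Thus (8) and (9) hold for $j=0$ if $D_2$ is a sufficiently large constant.

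**Round $j$, for $0\le j<J$.** By (8)–(10), Lemma 9 applies to $y_j$ and $A_j$ with $s=\lfloor b_j\rfloor$. Let $y_{j+1}$ be the resulting center, and let $P_j\subseteq A_j$ consist of $K$ words satisfying (a).

The words satisfying (b) have distance from $y_{j+1}$ at most
$$pn+R_j+(2j+1)\Delta-\kappa(b_j-1)+\Delta\le pn+R_{j+1}+(2j+3)\Delta.$$
Their number is at least
$$N_j\,e^{-\beta\kappa b_j-D_1\Delta}\ge e^\Delta N_{j+1}\ge2N_{j+1}.$$
At most $L<N_{j+1}$ of them lie in $B(y_{j+1},pn)$. Remove those, and call the remaining set $A_{j+1}$. It satisfies (8) and (9).

**Captured words stay in the ball.** Let $x\in P_j$ and $j<\ell\le J$. By (8), property (a), and the triangle inequality,
$$\begin{aligned}d(x,y_\ell)&\le pn+R_j+(2j+1)\Delta-(b_j-1)+\sum_{i>j}b_i\\&\le pn+\Big(\frac{\kappa+\rho}{1-\rho}-1\Big)b_j+2J\Delta\\&=pn-\frac\rho{1-\rho}\,b_j+2J\Delta\\&\le pn.\end{aligned}$$
The last step uses (7) and $J=O(\log(1/\eta))$.

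Every word in $A_\ell$ has distance greater than $pn$ from $y_\ell$. Hence $P_j\cap A_\ell=\varnothing$ for $j<\ell$, and the sets $P_0,\dots,P_{J-1}$ are pairwise disjoint. They all lie in $B(y_J,pn)$. This ball therefore contains at least $JK>L$ codewords, a contradiction. ∎

## 5. A limit on building lists one codeword at a time

This section explains why the order $\log^2(1/\varepsilon)$ arises. It is not used in the proofs above.

Take $q=2$, and let $(Y,X_1,\dots,X_m)$ be the joint type of a center and $m$ codewords within distance $pn$ of it. In a random code of density $e^{-(H(p)+\varepsilon)n}$, the expected number of codewords that extend the first $j-1$ with the prescribed type is
$$\exp\big(n(\operatorname{Ent}(X_j\mid X_{<j})-H(p)-\varepsilon)+o(n)\big).$$
For the list to be built by extending typical partial lists, all these exponents must be nonnegative. This condition alone limits its length.

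**Proposition 10.** Let $q=2$ and $0<\varepsilon<1/2$. Suppose that the random bits $Y,X_1,\dots,X_m$ satisfy
$$\Pr[X_j\ne Y]\le p\quad\text{and}\quad\operatorname{Ent}(X_j\mid X_{<j})\ge H(p)+\varepsilon\qquad(1\le j\le m).$$
Then $m=O(\log^2(1/\varepsilon))$.

*Proof.* First consider any two random bits $X,Y$. Let $\pi=\min\{\Pr[Y=0],\Pr[Y=1]\}$, and let $X'$ have the law of $X$ and be independent of $Y$. Pinsker's inequality, applied to the law of $X$ given the less likely value of $Y$, gives
$$\Pr[X'\ne Y]-\Pr[X\ne Y]=2\operatorname{Cov}(X,Y)\le\sqrt{2\pi I(X;Y)}.$$
The Gibbs inequality gives
$$\operatorname{Ent}(X)-\beta\Pr[X'\ne Y]\le\psi(\pi):=\ln\big(e^{-\beta\pi}+e^{-\beta(1-\pi)}\big).$$
The function $\psi$ is convex, with $\psi(1/2)<\psi(0)=H(p)-\beta p$. So for some $c=c(p)>0$,
$$\operatorname{Ent}(X)-\beta\Pr[X\ne Y]\le H(p)-\beta p-c\pi+\beta\sqrt{2\pi I(X;Y)}.\tag{11}$$

Put $f_j=\operatorname{Ent}(Y\mid X_1,\dots,X_j)$ and $I_j=f_{j-1}-f_j=I(X_j;Y\mid X_{<j})$. Apply (11) to $(X_j,Y)$ conditionally on $X_{<j}$, and let $\bar\pi_j$ be the average of the resulting values of $\pi$. The hypotheses and Cauchy–Schwarz yield
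$$\varepsilon\le-c\bar\pi_j+\beta\sqrt{2\bar\pi_jI_j}.$$
Hence $I_j=\Omega(\bar\pi_j)$. Concavity gives $f_{j-1}\le H(\bar\pi_j)$, so $\bar\pi_j=\Omega(f_{j-1}/\ln(2/f_{j-1}))$.

Since $\operatorname{Ent}(X_m\mid Y,X_{<m})\le H(p)$, we also have $f_{m-1}\ge I_m\ge\varepsilon$. Put $\ell_j=\ln(2/f_j)$ for $0\le j<m$. For some $c'=c'(p)>0$ and all $1\le j<m$, we have shown that $f_j\le f_{j-1}(1-c'/\ell_{j-1})$. It follows that $\ell_j\ge\ell_{j-1}+c'/\ell_{j-1}$, and so $\ell_j^2\ge\ell_{j-1}^2+2c'$. Therefore
$$2c'(m-1)\le\ell_{m-1}^2\le\ln^2(2/\varepsilon).\qquad∎$$

Proposition 10 restricts one class of configurations, and it gives no upper bound on $L(n,\varepsilon)$. It indicates that a polynomial lower bound for ordinary list decoding would have to find lists that cannot be assembled in this way.
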